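# ON MINIMAL UNAVOIDABLE SETS

Claude

*Autonomous unpublished manuscript*

## 1. The results.

In this paper we construct discrete sets in $\mathbf C^n$ which are met by every nondegenerate entire map, but which lose this property when any one of their points is deleted (theorems 1.1 and 1.2). This answers a question of Rosay and Rudin from 1988 [RR]. We also obtain non-tame discrete sets whose complements are Oka manifolds (corollary 1.3).

Throughout the paper $n\ge2$, discrete sets are assumed to be closed, $B$ is the open unit ball of $\mathbf C^n$, and $JF$ is the Jacobian determinant of a holomorphic map $F$. The map is *nondegenerate* if $JF\not\equiv0$. A set $E\subset\mathbf C^n$ is *unavoidable* by a class of holomorphic maps $\mathbf C^n\to\mathbf C^n$ if it meets the image of each map in the class. When no class is named we mean the class of all nondegenerate maps.

Rosay and Rudin proved that unavoidable discrete sets exist [RR, theorem 4.5]. Among the questions closing their paper they asked whether a discrete set which is unavoidable by some class of maps must remain so after one point has been removed [RR, question 5]. For injective maps this is true. The deleted point has at most one preimage, and we can avoid it by precomposing with a Fatou–Bieberbach map. In general the preimage of a point can be infinite, and the answer is negative.

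**1.1 Theorem.** *For every $n\ge2$ there is an unavoidable discrete set $E\subset\mathbf C^n$ such that each proper subset of $E$ is avoided by a holomorphic map $F\colon\mathbf C^n\to\mathbf C^n$ with $JF\equiv1$.*

Thus the same set $E$ is a minimal unavoidable set for nondegenerate maps, for locally biholomorphic maps, and for maps with Jacobian one. The precise result requires two definitions.

**Definition 1.** A holomorphic map $G$ from a domain in $\mathbf C^n$ to $\mathbf C^n$ *weakly avoids* a set $S$ if $JG=0$ at every point of $G^{-1}(S)$.

**Definition 2.** A complex manifold $Y$ is *Oka* if every holomorphic map from a neighborhood of a compact convex set $L\subset\mathbf C^N$ to $Y$ is a uniform limit on $L$ of holomorphic maps $\mathbf C^N\to Y$ (see [For2]).

**1.2 Theorem.** *For every $n\ge2$ there is a discrete set $E\subset\mathbf C^n$ with the following properties.*

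(a) *There is a constant $C$ such that $|JG(0)|\le C$ for every holomorphic map $G\colon B\to\mathbf C^n$ which weakly avoids $E$.*

(b) *For each $a\in E$ and $r>0$ there is a holomorphic map $F\colon\mathbf C^n\to\mathbf C^n$ such that $JF\equiv1$, the set $F^{-1}(E\setminus\{a\})$ is finite, and $F$ has a holomorphic right inverse on $rB$.*

(c) *The complement of every proper subset of $E$ is an Oka manifold.*

By (a), the Kobayashi–Eisenman volume form of $\mathbf C^n\setminus E$ is bounded below by a positive multiple of the euclidean one. By (c), this manifold becomes Oka when any one of its punctures is filled in.

Recall that an infinite discrete set is *tame* if an automorphism of $\mathbf C^n$ maps it onto $\mathbf N\times\{0\}^{n-1}$. Complements of tame sets are Oka [For2, §5.6].

**1.3 Corollary.** *Let $E$ be as in theorem 1.2, let $a\in E$, and let $Y$ be the Oka manifold $\mathbf C^n\setminus(E\setminus\{a\})$.*

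(a) *There is no injective holomorphic map $\mathbf C^n\to Y$. In particular, $E\setminus\{a\}$ is not tame.*

(b) *There is no nondegenerate holomorphic map from $\mathbf C^n$ to $Y\setminus\{a\}$ or to the blow-up of $Y$ at $a$.*

We mention the closest earlier results. Winkelmann [Win] extended the construction of Rosay and Rudin to Stein manifolds and obtained discrete sets with measure hyperbolic complements. Kusakabe [Kus, example A.3] found discrete sets in $\mathbf C^n$ whose blow-ups admit no nondegenerate map from $\mathbf C^n$. Du [Du, theorem 4.1] constructed discrete sets which no nondegenerate entire map weakly avoids. These results give the rigidity of a whole infinite set. The new feature of theorem 1.2 is that the rigidity depends on each individual point.

In the opposite direction, a connected manifold is Oka if the complement of a proper closed subvariety is Oka [ADGWX, theorem 1.9]. Projective counterexamples to the converse, with subvarieties of codimension two, are given in [OL, corollary 1.4].

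The proof uses maps with Jacobian one which send a prescribed large finite set to the point $a$. We compose them with shears of high degree, so that their images become very thin outside a given ball $K$. Consider a map with values in the union of $K$ and such an image. If it goes far outside $K$, it must factor through our map on a large open set, and therefore it takes the value $a$ (proposition 3.1). We then use the normal families argument of [RR, lemma 4.3], in the form involving regular points as in [Du], to block all other ways of leaving $K$.

The construction leaves the following questions.

*Problem 1.* Does every unavoidable discrete set contain a minimal one?

*Problem 2.* How slowly can the number of points in $E\cap rB$ grow if $E$ is a minimal unavoidable set?

Section 2 contains three lemmas, and section 3 contains the inductive step. The results stated above are proved in section 4.

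## 2. Preliminaries.

We write points of $\mathbf C^n$ as $(x,y)\in\mathbf C\times\mathbf C^{n-1}$. We denote the euclidean norm by $|\cdot|$, the maximum norm by $\|\cdot\|$, and the open euclidean ball with center $p$ and radius $r$ by $B(p,r)$. For $\rho\ge s\ge3$ we set
$$U_s=\{(x,y)\colon \|y\|\le\max(s,|x|)\},\qquad U_s(\rho)=U_s\cap\{|x|\le\rho\}.$$
In particular, $U_s(s)$ is the closed polydisc of radius $s$.

We use Hurwitz's theorem in the following form. If $h_m\to h$ locally uniformly and $Jh(p)\ne0$, then for large $m$ there are points $p_m\to p$ with $h_m(p_m)=h(p)$ and $Jh_m(p_m)\ne0$. Consequently, weak avoidance of a set passes to locally uniform limits.

**2.1 Lemma.** *For each $s\ge3$ there is an injective holomorphic map $\Phi_s\colon\mathbf C^n\to U_s$ with $J\Phi_s\equiv1$ whose image contains $csB$, where $c>0$ does not depend on $s$. Every finite set in $\mathbf C^n$ is avoided by an injective entire map with Jacobian one.*

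*Proof.* Put $y_n=x$ and define an automorphism $\Theta(x,y)=(x',y')$ of $\mathbf C^n$ by
$$x'=y_1/2,\qquad y_i'=y_{i+1}/2+y_i^2\quad(1\le i\le n-1).$$
If $t=\|y\|>\max(3,|x|)$, then $\|y'\|\ge t^2-t/2>2t$ and $|x'|\le t/2$. Hence the orbits starting outside $U_3$ tend to infinity, and the basin of attraction $\Omega$ of the origin lies in $U_3$.

All eigenvalues of $\Lambda=d\Theta(0)$ have modulus $1/2$. By [RR, theorem 9.1], the maps $\Lambda^{-k}\Theta^k$ converge to a biholomorphic map of $\Omega$ onto $\mathbf C^n$. Its Jacobian is one because $J\Theta$ is constant. Let $\Phi_3$ be its inverse and set $\Phi_s(\zeta)=(s/3)\Phi_3(3\zeta/s)$.

The complement of $U_3$ contains arbitrarily large balls, so a translate of $\Phi_3$ avoids any given finite set. ♠

We call a map *triangular* if it has the form
$$\Psi(x,y)=\Bigl(Q(x),\ H(x)+\bigl(y_1/Q'(x),\,y_2,\dots,y_{n-1}\bigr)\Bigr),\tag{1}$$
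where $Q\colon\mathbf C\to\mathbf C$ and $H\colon\mathbf C\to\mathbf C^{n-1}$ are entire and $Q'$ has no zeros. Such a map satisfies $J\Psi\equiv1$.

**2.2 Lemma.** *Let $P\subset\{|x|>\rho\}$ be a finite subset of $\mathbf C^n$ whose points have distinct first coordinates. Every triangular map can be approximated, uniformly on compact subsets of $\{|x|\le\rho\}$, by triangular maps which send $P$ to the origin.*

*Proof.* We use the following version of the Gunning–Narasimhan theorem [GN], which is a special case of [For1, theorem 2.1]:

*If $L\subset\mathbf C$ is a closed disc and $X\subset\mathbf C$ is finite, every holomorphic function without critical points near $L\cup X$ is a uniform limit on $L$ of entire functions without critical points which agree with it on $X$.*

Let $X$ be the set of first coordinates of the points in $P$. Let $L$ be a disc about $0$, of radius slightly larger than $\rho$, which misses $X$. Apply the theorem to the function which equals $Q$ near $L$ and equals $x-x_i$ near each $x_i\in X$. This gives the new function $Q$. The condition that $P$ be sent to $0$ now prescribes the values of the new $H$ on $X$, and we obtain $H$ from Runge's theorem with interpolation. ♠

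The next lemma is a theorem of Bloch type for maps defined only on a part of the ball. Its conclusion does not depend on the shape of that part.

**2.3 Lemma.** *Let $\rho\ge s\ge3$ and $0<\tau<1$. Let $\mathcal J\subset\mathcal O(B)$ be a compact set which does not contain the zero function. There is an $\eta>0$ with the following property. Suppose that $\rho\le\sigma<\rho+1$, that $D\subset B$ is an open set meeting $\tau B$, and that $h=(x,y)\colon D\to U_s(\rho+1)$ is a holomorphic map such that*

(i) *$|x|>\sigma$ on $D$, and $|x|$ tends to $\sigma$ at every point of $B\cap\partial D$;*

(ii) *$Jh=\lambda J$ on $D$ for some $\lambda\ge1$ and $J\in\mathcal J$.*

*Then $h(\{p\in D\colon Jh(p)\ne0\})$ contains a ball of radius $\eta$.*

*Proof.* All constants below depend only on $n,\rho,\tau$ and $\mathcal J$. Let $u=\log(|x|/\sigma)$ on $D$ and $u=0$ on $B\setminus D$. This function is continuous and plurisubharmonic, and $0\le u\le\log(4/3)<1/2$.

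We first find a ball on which $u$ is at most twice its value at the center. Put $\delta=(1-\tau)/4$. For $p\in D$ let $j(p)\ge1$ be the integer with $2^{-j(p)-1}<u(p)\le2^{-j(p)}$, and put $r(p)=\delta/j(p)^2$. Start at a point of $D\cap\tau B$. If $u>2u(p)$ at some point of $B(p,r(p))$, move to that point and repeat. Each move decreases $j$, so the process stops. Since $\delta\sum j^{-2}<2\delta$, the final point $p$ satisfies
$$B(p,r)\subset(\tau+2\delta)B,\qquad u\le2u(p)\le2^{1-j}\ \text{ on }B(p,r),$$
where $j=j(p)$ and $r=r(p)$.

We claim that $B(p,r/16)\subset D$. Restrict $u$ to a complex line through $p$, with an isometric coordinate $\zeta$ centered at $p$. Let $\mu=\Delta u/2\pi$ be the Riesz measure of the restriction. Jensen's formula gives
$$\mu(\{|\zeta|\le r/2\})\log2\le u(p)<\log2,$$
so this disc has mass less than one.

Let $Z_0$ be the zero set of $u$ in $\{|\zeta|\le r/2\}$. Suppose that some component of $Z_0$ misses the circle $|\zeta|=r/2$. Then it has a smoothly bounded neighborhood $W\Subset\{|\zeta|<r/2\}$ with $\partial W\subset D$. By Green's formula,
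$$\mu(W)=\frac1{2\pi}\int_{\partial W}d\arg x$$
is an integer, and hence it is zero. Thus $u$ is harmonic in $W$ and positive on $\partial W$. This is impossible since $u$ has a zero in $W$.

Therefore each $\zeta_0\in Z_0$ is joined to the circle by a continuum on which $u=0$. Beurling's projection theorem [Ran, §4.5] gives
$$u(p)\le\frac4\pi\sqrt{\frac{2|\zeta_0|}{r}}\cdot2u(p).$$
Hence $|\zeta_0|\ge\pi^2r/128>r/16$, which proves the claim.

On $B(p,r/16)$ the real part of $\log x$ oscillates by at most $2^{1-j}$, and $h$ is bounded. By Cauchy's estimates, on $B(p,r/32)$ we have $|dx|\le C2^{-j}/r$ and $|dy|\le C/r$. It follows that
$$|J|\le|Jh|\le C'2^{-j}r^{-n}\quad\text{on }B(p,r/32).$$

By compactness of $\mathcal J$ there are $N$ and $c_0>0$ such that every member of $\mathcal J$ has, at every point of $(\tau+2\delta)\overline B$, a derivative of order at most $N$ of modulus at least $c_0$. Cauchy's estimates then give
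$$\sup_{B(p,r/32)}|J|\ge c_1r^N.$$
Since $r=\delta/j^2$, the last two inequalities bound $j$ from above. Hence $r\ge r_0$ for a constant $r_0>0$.

We have found a point $p'\in B(p,r/32)$ with $|Jh(p')|\ge c_1r_0^N/2$, and $h$ is holomorphic and bounded by a fixed constant on $B(p',r_0/32)$. The inverse function theorem with bounds provides $\eta$. ♠

## 3. Extension of triangular maps.

If $K$ is a closed ball, we denote by $K^+$ the concentric closed ball whose radius is larger by one.

**3.1 Proposition.** *Let $K\subset\mathbf C^n$ be a closed ball and let $a\in\mathbf C^n$. Let $S\subset\mathbf C^n$ be a finite set, none of whose points has the same first coordinate as $a$. Let $\rho\ge s\ge3$, and let $\Psi$ be a triangular map such that*
$$\Psi(U_s(\rho))\subset\operatorname{int}K,\qquad \Psi(U_s\cap\{|x|=\rho\})\cap S=\emptyset.$$
*Given $\epsilon>0$ and $0<\tau<1$, there is a triangular map $\widetilde\Psi$ such that*

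(i) *$|\widetilde\Psi-\Psi|<\epsilon$ on $U_s(\rho)$;*

(ii) *$\widetilde\Psi(U_s\cap\{\rho\le|x|\le\rho+1\})\cap S=\emptyset$;*

(iii) *if a holomorphic map $G\colon B\to\mathbf C^n$ takes values in $K\cup\widetilde\Psi(U_s(\rho+1))$, weakly avoids $a$, and satisfies $|JG(0)|\ge1$, then $G(\tau B)\subset K^+$.*

*Proof.* After translating the target we may assume that $a=0$. Put $R=\rho+1$ and $\tau'=(1+\tau)/2$. Choose $A\ge1$ such that $|JG(0)|<A$ for all holomorphic maps $G\colon\frac12B\to K$. The set
$$\mathcal J=\{J\in\mathcal O(B)\colon |J(0)|\ge1,\ \ |J(p)|\le2^nA(1-|p|)^{-n}\text{ for all }p\in B\}$$
is compact. Let $\eta$ be given by lemma 2.3 for $\rho,s,\tau'$ and $\mathcal J$.

Choose a finite set $P\subset\{|x|>\rho\}$, with distinct first coordinates, which meets every ball of radius $\eta$ contained in $U_s(R)\cap\{|x|>\rho\}$. By lemma 2.2 there is a triangular map $\Psi_0$ which sends $P$ to $0$, is within $\epsilon/2$ of $\Psi$ on $U_s(\rho)$, and satisfies the same hypotheses as $\Psi$. From now on $Q$ denotes the first component of $\Psi_0$. A *branch* will mean a local inverse of $Q$.

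We note that

$$\text{the quotient of two distinct branches is nonconstant.}\tag{2}$$

Indeed, if the quotient were a constant $c$, then $Q(cx)\equiv Q(x)$. Differentiation at $0$ gives $c=1$.

Next we choose $\sigma\in(\rho,R)$ with the following properties:

- $(\sigma1)$ $\Psi_0(U_s(\sigma))\subset K$, and $\Psi_0(U_s\cap\{\rho\le|x|\le\sigma\})$ misses $S$;
- $(\sigma2)$ the curve $Q(\{|x|=\sigma\})$ does not contain the first coordinate of any point of $S$;
- $(\sigma3)$ there are only finitely many pairs $x\ne x'$ with $|x|=|x'|=\sigma$ and $Q(x)=Q(x')$.

The first condition holds when $\sigma$ is close to $\rho$, and the second excludes countably many values. For the third, consider
$$\Gamma=\{(x,x')\colon x\ne x',\ Q(x)=Q(x')\}.$$
This is a closed smooth curve in $\mathbf C^2$ because $Q$ is locally injective. By (2), its subset $\{|x|=|x'|\}$ is a countable union of points and real-analytic arcs. If $(\sigma3)$ fails, then by compactness and real analyticity $\Gamma\cap\{|x|=|x'|=\sigma\}$ contains an arc. Hence $|x|\equiv\sigma$ on one of the countably many arcs just mentioned. So $(\sigma3)$ also excludes only countably many values.

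For $m\ge1$ we define triangular maps $\Psi_m$ by
$$q_m(x)=(x/\sigma)^mQ(x),\qquad \Psi_m(x,y)=\Psi_0(x,y)+(0,q_m(x),0,\dots,0).$$
Each of them sends $P$ to $0$. We shall prove that $\widetilde\Psi=\Psi_m$ has the required properties when $m$ is large. Property (i) is clear since $\rho<\sigma$.

Suppose that, along a subsequence, points $(x_m,y_m)\in U_s(R)$ converge to $(x,y)$ and $\Psi_m(x_m,y_m)$ converges to a point $b\in\mathbf C^n$. Then one of the following holds:
$$|x|<\sigma\text{ and }b=\Psi_0(x,y);\qquad |x|=\sigma\text{ and }b_1=Q(x);\qquad |x|>\sigma\text{ and }b_1=Q(x)=0.\tag{3}$$
Together with $(\sigma1)$, $(\sigma2)$ and the assumption on $S$, this proves (ii) for large $m$. For (iii) we need the following lemma.

**3.2 Lemma.** *Let $m$ run through an infinite set of positive integers. Let $G_m\colon B\to K\cup\Psi_m(U_s(R))$ be holomorphic maps which weakly avoid $0$ and satisfy $JG_m=\lambda_mJ_m$, where $\lambda_m\ge1$ and $J_m\in\mathcal J$. Then the sequence $G_m$ is locally bounded on $\tau'B$, and each of its limit maps sends $\tau'B$ into $K$.*

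*Proof.* Write $G_m=(f_m,g_m,\widehat G_m)$, where $\widehat G_m$ consists of the last $n-2$ components. Choose $M$ with $K\cup\Psi_0(U_s(R))\subset MB$. Then $f_m$ and $\widehat G_m$ are bounded by $M$, and at each $p\in B$ we have
$$|g_m(p)|\le M\quad\text{or}\quad|g_m(p)-q_m(x)|\le M\ \text{ for some }x\text{ with }|x|\le R,\ Q(x)=f_m(p).\tag{4}$$

Assume that the sequence is not locally bounded on $\tau'B$. After passing to a subsequence, the maximum of $|g_m|$ on some compact subset of $\tau'B$ tends to infinity, while $f_m\to f$ and $J_m\to J\in\mathcal J$ locally uniformly on $B$. We shall construct a map $h$ to which lemma 2.3 applies.

*Step 1: $f$ is not constant.* Define a holomorphic vector field $X_m$ on $B$ by $X_m\phi=J(f_m,\phi,\widehat G_m)$. If $f$ is constant, then $X_m\to0$ uniformly on $\frac12B$. The complex integral curve of $X_m$ through $0$ is then defined on a disc of radius $T_m\to\infty$.

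The function $f_m$ is constant along this curve. Let $N$ bound the number of solutions of $Q(x)=z$ in $\{|x|\le R\}$, for all $z$. By (4), the values of $g_m$ on the curve form a connected subset of a union of $N+1$ discs of radius $M$. Cauchy's estimate gives
$$1\le|JG_m(0)|=|X_mg_m(0)|\le2M(N+1)/T_m,$$
which is false for large $m$.

*Step 2: Local coordinates.* Let $Z\subset\mathbf C$ be the finite set consisting of $0$ and the values $Q(x)$ for the pairs in $(\sigma3)$. By step 1,
$$\Sigma=\{df=0\}\cup f^{-1}(Z)$$
is a proper analytic subset of $B$. In suitable linear coordinates, each point of $B$ is the center of arbitrarily small polydiscs whose distinguished boundaries miss $\Sigma$. Thus locally uniform bounds for holomorphic functions extend across $\Sigma$ by the maximum principle.

Let $p_0\notin\Sigma$ and $z_0=f(p_0)$. Complete $f$ to a local coordinate system $(f,t)$ at $p_0$. For large $m$, the maps $(f_m,t)$ have inverses $\chi_m$ on a fixed connected neighborhood $V\times T$ of $(z_0,t(p_0))$, and $\chi_m$ converges to the inverse of $(f,t)$. We take $V$ bounded away from $0$ and put $\gamma_m=g_m\circ\chi_m$.

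Call a branch $\xi$ at $z_0$ *relevant* if $|\xi(z_0)|\le R$. There are finitely many relevant branches. If $V$ is small, (4) shows that at each point $(z,t)\in V\times T$
$$|\gamma_m(z,t)|\le M\quad\text{or}\quad\bigl|\gamma_m(z,t)-z\,(\xi(z)/\sigma)^m\bigr|\le M\ \text{ for a relevant branch }\xi.\tag{5}$$

Now consider the manifold
$$\mathcal M=\{(p,x)\in B\times\mathbf C\colon Q(x)=f(p),\ |x|>\sigma\}.$$
Its projection to $B$ is locally biholomorphic. On each relatively compact open subset of $\mathcal M$ there is, for large $m$, a unique holomorphic function $x_m$ close to $x$ with $Q(x_m)=f_m$. Locally $x_m=\xi\circ f_m$, where $\xi$ is the branch with $\xi\circ f=x$.

We call a point of $\mathcal M$ *good* if it has a neighborhood on which
$$|g_m-q_m(x_m)|\le M\quad\text{for all large }m.$$
The set of good points is open. In the coordinates above, a point is good precisely when the second inequality in (5), for the corresponding branch, holds on a fixed neighborhood of the point for all large $m$.

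*Step 3: After passing to a subsequence, there is a good point over $\tau'B$.* The sequence $g_m$ is not locally bounded on $\tau'B\setminus\Sigma$. Hence we may assume that $|g_m(p_m)|\to\infty$ for some points $p_m\to p_0\in\tau'B\setminus\Sigma$. We use the coordinates of step 2 on a neighborhood of $p_0$ in $\tau'B$.

Call a relevant branch *inner* if $|\xi(z_0)|<\sigma$ and *outer* if $|\xi(z_0)|>\sigma$. Since $z_0\notin Z$, at most one branch $\xi_0$ satisfies $|\xi_0(z_0)|=\sigma$. If it exists, we take $V$ to be a disc in the coordinate $\log\xi_0$. After shrinking $V$, there are numbers $1<\theta_1<\theta_2$ such that on $V$ the inner branches have modulus less than $\sigma$, the branch $\xi_0$ has modulus at most $\theta_1\sigma$, and the outer branches have modulus at least $\theta_2\sigma$.

For large $m$, an outer branch in (5) gives $|\gamma_m|\ge C^{-1}\theta_2^m$. All other alternatives give $|\gamma_m|\le C\theta_1^m$. Since $V\times T$ is connected, one of these two estimates holds on all of $V\times T$. We may assume that it is the same one for all $m$.

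Suppose first that only outer branches occur. By (2) there is a point of $V$ at which their moduli are pairwise distinct. On a small disc $V'$ about this point, the corresponding functions $z(\xi/\sigma)^m$ differ from each other by more than $2M$ when $m$ is large. By connectedness, a single branch satisfies (5) on all of $V'\times T$. Along a subsequence this branch does not depend on $m$, and we obtain good points.

Suppose next that no outer branch occurs. Then there is a constant $M_1$ such that at each point of $V\times T$
$$|\gamma_m|\le M_1\quad\text{or}\quad|\gamma_m-z(\xi_0/\sigma)^m|\le M.\tag{6}$$
The branch $\xi_0$ must exist because $|g_m(p_m)|\to\infty$. Choose a constant $M_2>1$ so large that $|z(\xi_0/\sigma)^m|>M_1+M$ on
$$W_m=\{z\in V\colon|\xi_0(z)/\sigma|^m>M_2\}.$$
In the coordinate $\log\xi_0$, the set $W_m$ is the intersection of a disc and a half-plane, so it is connected.

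The two alternatives in (6) exclude each other on $W_m\times T$. For large $m$ this set contains $\chi_m^{-1}(p_m)$, and the second alternative holds at that point. Hence it holds on all of $W_m\times T$. The sets $W_m$ increase to $V\cap\{|\xi_0|>\sigma\}$, so we again obtain good points.

*Step 4: The good points form a union of components of $\mathcal M$.* Let $(p_0,x_0)\in\mathcal M$ be a limit of good points, with $p_0\notin\Sigma$. Let $\xi$ be the branch with $\xi(z_0)=x_0$. We take $V$ to be a small disc about $z_0$ on which $|\xi|\ge\theta\sigma$ for some $\theta>1$. By (2) we may also assume that, for each relevant branch $\tilde\xi\ne\xi$, the quotient $\psi=\tilde\xi/\xi$ has no critical points in $V\setminus\{z_0\}$.

Choose a good point on the branch $\xi$ with coordinates $(z_1,t_1)\in V\times T$ and $z_1\ne z_0$. For large $m$, the function
$$v_m=\gamma_m-z(\xi/\sigma)^m$$
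satisfies $|v_m|\le M$ on a fixed neighborhood $O$ of $(z_1,t_1)$. Write $C_r=\{|z-z_0|=r\}$. Choose $0<r_1<r_2$ such that $C_r\subset V$ and $C_r\times T$ meets $O$ whenever $r_1\le r\le r_2$.

Consider the points $z$ of the annulus $r_1\le|z-z_0|\le r_2$ at which
$$|z(\xi/\sigma)^m-z(\tilde\xi/\sigma)^m|\le3M$$
for some relevant branch $\tilde\xi\ne\xi$. At such a point $|1-\psi(z)^m|\le C\theta^{-m}$. Hence $\psi(z)$ lies within $O(\theta^{-m})$ of an $m$-th root of unity. Since $\psi$ has no critical points on the closed annulus, all these points are covered by $O(m)$ discs of radius $O(\theta^{-m})$.

For large $m$ we can therefore choose $r\in[r_1,r_2]$, depending on $m$, such that $C_r$ misses these discs. We also have $|z(\xi/\sigma)^m|>3M$ on $V$. By (5), at each point of $C_r\times T$ either $|v_m|\le M$ or $|v_m|>2M$. This set is connected and meets $O$, so $|v_m|\le M$ on all of it. The maximum principle in $z$ gives $|v_m|\le M$ on $\{|z-z_0|\le r_1\}\times T$. Thus $(p_0,x_0)$ is good.

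A component of $\mathcal M$ remains connected when the points over $\Sigma$ are removed. If it contains a good point, it follows that all its points not lying over $\Sigma$ are good. The remaining points are good by the maximum principle.

*Step 5: The limit map.* Let $\widetilde D$ be a component of $\mathcal M$ which contains a good point over $\tau'B$. Its projection to $B$ is injective. Indeed, if two distinct branches $\xi,\tilde\xi$ gave good points over the same point $p$, then
$$q_m(\xi\circ f_m)-q_m(\tilde\xi\circ f_m)$$
would be bounded near $p$. Since $f$ is open, (2) gives points near $p$ at which $f\ne0$ and $|\xi\circ f|\ne|\tilde\xi\circ f|$. At these points the difference tends to infinity, a contradiction.

We identify $\widetilde D$ with its image $D\subset B$, so $x$ and $x_m$ become functions on $D$. A triangular map is an affine bijection on each fiber $\{x=\text{const}\}$. Hence on every relatively compact open subset of $D$ there is, for large $m$, a unique holomorphic map $h_m=(x_m,y_m)$ such that
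$$G_m=\Psi_m\circ h_m.$$
Since all points of $D$ are good, the maps $h_m$ are locally bounded. After passing to a subsequence they converge to a holomorphic map $h=(x,y)$ on $D$. We have $Jh_m=JG_m=\lambda_mJ_m$ and $J\not\equiv0$. Therefore $\lambda_m$ converges to some $\lambda\ge1$, and $Jh=\lambda J$.

We claim that $h(D)\subset U_s(R)$. By (2) and the openness of $f$, there is a dense set of points $p\in D$ such that $f(p)\ne0$ and no solution $x'\ne x(p)$ of $Q(x')=f(p)$ has the same modulus as $x(p)$. At such a point $G_m(p)\to\infty$. Hence for large $m$ we have $G_m(p)=\Psi_m(x'_m,y'_m)$ with $(x'_m,y'_m)\in U_s(R)$, and
$$|q_m(x'_m)-q_m(x_m(p))|\le2M.$$
Taking $m$-th roots shows that $|x'_m|\to|x(p)|$. By the choice of $p$, it follows that $x'_m\to x(p)$. Thus $(x'_m,y'_m)=h_m(p)$ for large $m$, and so $h(p)\in U_s(R)$. The claim follows by continuity.

The function $x$ is bounded and $\widetilde D$ is closed in $\mathcal M$. Hence $|x|$ tends to $\sigma$ at every point of $B\cap\partial D$, and lemma 2.3 applies to $h$. By the choice of $P$ there is a point $p\in D$ with $h(p)\in P$ and $Jh(p)\ne0$. By Hurwitz's theorem, for large $m$ there is a point at which $h_m\in P$ and $Jh_m\ne0$. At this point $G_m=0$ and $JG_m\ne0$, contrary to the hypothesis. This proves that the sequence $G_m$ is locally bounded on $\tau'B$.

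Finally, let $G$ be a limit map on $\tau'B$. It is nondegenerate because $|JG(0)|\ge1$. By (3) and $(\sigma1)$, the part of its image outside $K$ lies in the set
$$\bigl(Q(\{|x|=\sigma\})\cup\{0\}\bigr)\times\mathbf C^{n-1},$$
which has no interior. Hence the open set $G^{-1}(\mathbf C^n\setminus K)$ is empty. ♠

We now complete the proof of proposition 3.1. Suppose that (iii) fails for $\widetilde\Psi=\Psi_m$ for infinitely many $m$, and let $G_m$ be maps for which it fails. We claim that for large $m$
$$(1-|p|)^n|JG_m(p)|\le2^nA\qquad(p\in B).\tag{7}$$

We prove this by a rescaling of the kind used in Brody's lemma [Bro]. If the claim is false, then for infinitely many $m$ there is a $t_m<1$ such that the maximum of $(t_m-|p|)^n|JG_m(p)|$ on $t_m\overline B$ exceeds $2^nA$. Let it be attained at $p_m$, and put
$$d_m=(t_m-|p_m|)/2,\qquad G^*_m(p)=G_m(p_m+d_mp)\quad(p\in B).$$
Then $\lambda_m=|JG_m^*(0)|>A$ and $|JG^*_m|\le2^n\lambda_m$ on $B$. Hence $JG_m^*/\lambda_m\in\mathcal J$. By lemma 3.2, a subsequence of $G_m^*$ converges to a map $\tau'B\to K$ whose Jacobian at $0$ has modulus at least $A$. This contradicts the choice of $A$ and proves (7).

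By (7) we have $JG_m\in\mathcal J$ for large $m$. Lemma 3.2 now shows that a subsequence of $G_m$ converges, uniformly on $\tau B$, to a map with values in $K$. Thus $G_m(\tau B)\subset K^+$ for some $m$, contrary to the choice of $G_m$. ♠

## 4. Proof of theorems 1.1 and 1.2.

*Proof of theorem 1.2.* Fix numbers $0<\tau_k<1$ with $\prod_{k\ge1}\tau_k\ge1/2$. Fix a sequence of integers $1\le\iota(k)\le k$ which takes every positive integer value infinitely often.

We construct $E$ by induction. At stage $k$ we shall have the following data:

- a closed ball $K_k=r_k\overline B$;
- a finite set $E_k=\{e_1,e_2,\dots\}$ of at least $k$ points with distinct first coordinates, numbered in their order of appearance;
- for each $j\le k$, a point $a_j=e_{\iota(j)}$, numbers $s_j\in[j+2,j+3)$ and $\rho_j\ge s_j$, and a triangular map $\Psi^j$.

The point $a_j$ and the number $s_j$ stay fixed once they are chosen, while $\rho_j$ and $\Psi^j$ will be modified. At stage $k$ we require that for all $j\le k$
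$$\Psi^j(U_{s_j}(\rho_j))\subset\operatorname{int}K_k,\qquad \Psi^j\bigl(U_{s_j}\cap\{s_j\le|x|\le\rho_j\}\bigr)\cap E_k\subset\{a_j\}.\tag{8}$$
We write $B_k=(r_k+2)B$. We begin with $E_1=\{0\}$, $s_1=\rho_1=3$, $\Psi^1=\mathrm{id}$, $r_1>3\sqrt n$ and $\epsilon_0=1$.

Suppose that stage $k$ has been reached, and let $j=\iota(k)$. Choose $0<\epsilon_k<\epsilon_{k-1}/2$ such that
$$2\epsilon_k<\operatorname{dist}\Bigl(\Psi^j\bigl(U_{s_j}\cap\{s_j\le|x|\le\rho_j\}\bigr),\ E_k\setminus\{a_j\}\Bigr).\tag{9}$$
The distance to the empty set is taken to be infinite. Apply proposition 3.1 to $\Psi^j$ with
$$K=K_k,\quad a=a_j,\quad S=E_k\setminus\{a_j\},\quad\epsilon=\epsilon_k,\quad\tau=(1+\tau_k)/2.$$
Replace $\Psi^j$ by the resulting map and $\rho_j$ by $\rho_j+1$. With these new values put
$$T_k=K_k\cup\Psi^j(U_{s_j}(\rho_j)).$$
Choose $r_{k+1}>(k+4)\sqrt n$ such that $T_k\subset\operatorname{int}K_{k+1}$.

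Choose a dense sequence $b_1,b_2,\dots$ in $B_{k+1}\setminus T_k$ whose first coordinates are distinct from each other and from those of the points in $E_k$. We claim that for some $\nu\ge1$ the set $E_{k+1}=E_k\cup\{b_1,\dots,b_\nu\}$ has the following property:

$(\mathrm D_k)$ *If a holomorphic map $G\colon B\to B_{k+1}$ weakly avoids $E_{k+1}$ and $|JG(0)|\ge1$, then $G(\tau_kB)\subset B_k$.*

Otherwise there is a counterexample $G_\nu$ for every $\nu$, and a subsequence converges to a map $G$. This map satisfies $|JG(0)|\ge1$ and weakly avoids $a_j$ and all the points $b_i$. The set $G(\{JG\ne0\})$ is open, lies in $B_{k+1}$, and contains none of the $b_i$. Hence it is contained in $T_k$, and by continuity $G(B)\subset T_k$.

By proposition 3.1 (iii), $G$ maps a neighborhood of $\tau_k\overline B$ into $K_k^+\subset B_k$. Therefore $G_\nu(\tau_kB)\subset B_k$ for some $\nu$. This contradiction proves the claim.

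The new points lie outside $T_k$, and $T_k$ contains the images $\Psi^i(U_{s_i}(\rho_i))$ for all $i\le k$. Together with (9) and proposition 3.1 (i), (ii), this shows that (8) holds at stage $k+1$ for the first $k$ maps.

To complete the step, choose $s_{k+1}\in[k+3,k+4)$ different from the moduli of the first coordinates of all points in $E_{k+1}$. Set $\rho_{k+1}=s_{k+1}$ and $\Psi^{k+1}=\mathrm{id}$. Then (8) holds for this map as well.

Let $E=\bigcup_kE_k$. The set $E$ is discrete because $E_{k+1}\setminus E_k$ misses $K_k$, and the balls $K_k$ increase to $\mathbf C^n$.

*Proof of (a).* Suppose that $G\colon B\to\mathbf C^n$ weakly avoids $E$ and $|JG(0)|\ge4^n$. The map $G_0(p)=G(p/2)$ is bounded on $B$, so its image lies in some $B_{k+1}$. Apply $(\mathrm D_k)$ to $G_0$, then $(\mathrm D_{k-1})$ to $G_0(\tau_kp)$, and continue down to $(\mathrm D_1)$. At each step the Jacobian at $0$ has modulus at least $2^n(\prod\tau_i)^n\ge1$. We conclude that $G(\frac14B)\subset B_1$. Cauchy's estimates now bound $|JG(0)|$ in terms of $r_1$ and $n$.

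*Proof of (b).* Each map $\Psi^j$ is modified infinitely often, so $\rho_j\to\infty$. Since $\sum_{i\ge k}\epsilon_i<2\epsilon_k$, its successive versions converge uniformly on compact subsets of $U_{s_j}$. It follows that the functions $Q$, $H$ and $1/Q'$ in (1) converge locally uniformly on $\mathbf C$. Hence the limit $\Psi^j_\infty$ is a triangular map.

Applying (9) for all $k$ with $\iota(k)=j$, we obtain
$$\Psi^j_\infty\bigl(U_{s_j}\cap\{|x|\ge s_j\}\bigr)\cap E\subset\{a_j\}.$$
The map $\Psi^j_\infty$ is locally biholomorphic on $\mathbf C^n$, so only finitely many points of the compact polydisc $U_{s_j}(s_j)$ are mapped to $E$. Let $\Phi_{s_j}$ be the injective map from lemma 2.1 and put
$$F_j=\Psi_\infty^j\circ\Phi_{s_j}.$$
Then $JF_j\equiv1$, and $F_j^{-1}(E\setminus\{a_j\})$ is finite.

Given $a\in E$ and $r>0$, we can choose $j$ with $a_j=a$, $s_j>r+3$ and $cs_j>r+1$. On $s_jB$ we have $|\Psi_\infty^j-\mathrm{id}|<1$. By Cauchy's estimate, $\Psi^j_\infty-\mathrm{id}$ has Lipschitz constant at most $1/2$ on $(r+1)\overline B$. The contraction principle gives a holomorphic right inverse of $\Psi^j_\infty$ on $rB$ with values in $(r+1)\overline B\subset\Phi_{s_j}(\mathbf C^n)$. Composing it with $\Phi_{s_j}^{-1}$ gives a right inverse of $F_j$.

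*Proof of (c).* Let $E'$ be a proper subset of $E$ and choose $a\in E\setminus E'$. Let $\phi$ be a holomorphic map from a neighborhood of a compact convex set $L\subset\mathbf C^N$ to $\mathbf C^n\setminus E'$. Choose $r$ with $\phi(L)\subset rB$. Let $F$ be given by (b), and let $F^*$ be its right inverse on $rB$.

The set $S=F^{-1}(E')$ is finite, and $F^*\circ\phi$ maps a neighborhood of $L$ to $\mathbf C^n\setminus S$. For $n\ge2$ the complement of a finite set in $\mathbf C^n$ is Oka ([Gro], [For2, §5.6]). Hence $F^*\circ\phi$ is a uniform limit on $L$ of holomorphic maps $\phi_\nu\colon\mathbf C^N\to\mathbf C^n\setminus S$. The maps $F\circ\phi_\nu$ avoid $E'$ and converge to $\phi$ uniformly on $L$. ♠

*Proof of theorem 1.1.* Let $E$ be as in theorem 1.2. Suppose that an entire map $F$ weakly avoids $E$. Applying (a) to the maps $p\mapsto F(p_0+tp)$ gives $t^n|JF(p_0)|\le C$ for all $t>0$ and $p_0\in\mathbf C^n$. Hence $JF\equiv0$. In particular, $E$ is unavoidable.

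Now let $a\in E$ and let $F$ be given by (b). By lemma 2.1 there is an entire map $\Phi$ with Jacobian one which avoids the finite set $F^{-1}(E\setminus\{a\})$. The map $F\circ\Phi$ has Jacobian one and avoids $E\setminus\{a\}$. ♠

*Proof of corollary 1.3.* Suppose that $F\colon\mathbf C^n\to Y$ is injective and holomorphic. Then $F^{-1}(a)$ has at most one point. Precomposing $F$ with a map from lemma 2.1 gives a nondegenerate map which avoids $E$, and this is impossible.

Every tame set can be mapped by an automorphism onto $\{(0,k,0,\dots,0)\colon k=4,5,\dots\}$, which misses $\Phi_3(\mathbf C^n)$. Hence every tame set is avoided by an injective entire map, and so $E\setminus\{a\}$ is not tame. This proves (a).

The assertion about $Y\setminus\{a\}=\mathbf C^n\setminus E$ has already been proved. Let $\pi\colon\widetilde Y\to Y$ be the blow-up at $a$ and let $F\colon\mathbf C^n\to\widetilde Y$ be holomorphic. The differential of $\pi$ is singular along $\pi^{-1}(a)$, so $\pi\circ F$ weakly avoids $E$. By the proof of theorem 1.1 it is degenerate. Since $\pi$ is biholomorphic outside a hypersurface, $F$ is degenerate as well. ♠
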